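# Normal varieties with a simple ring of differential operators are of klt type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on a normal complex variety every differential operator preserves the ideal of the locus where the variety is not of klt type. In particular, a normal affine variety whose ring of differential operators is simple is of klt type. No Gorenstein, log canonical or finite generation hypothesis is needed. This strengthens Van den Bergh's theorem that such varieties are Cohen–Macaulay.

## 1. Introduction

Let $X$ be a complex affine variety and $\mathcal D(X)$ its ring of differential operators. We ask how singular $X$ can be if $\mathcal D(X)$ is simple. The question arises whenever a theorem on differential operators is carried from smooth to singular varieties. For instance, Knop's classification [Kn] of graded cofinite subalgebras holds for normal $X$ such that $\mathcal D(X)$ is simple and its associated graded algebra is finitely generated.

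We use only one consequence of simplicity. Call $X$ *weakly $\mathcal D$-simple* if $\mathcal O(X)$ is a simple $\mathcal D(X)$-module, i.e., if every non-zero function is mapped to $1$ by some differential operator. In commutative algebra this property is usually just called $D$-simplicity.

The basic examples are the quotients of smooth affine varieties by reductive groups [Sm]. By [BGLM] and [Zh] they are of *klt type*: there is an effective $\mathbb Q$-divisor $\Gamma$ such that $(X,\Gamma)$ is Kawamata log terminal. The cubic cone of [BGG] is neither weakly $\mathcal D$-simple nor of klt type. Our main result is that the first property always forces the second.

**1.1. Theorem.** *Every normal weakly $\mathcal D$-simple variety is of klt type. In particular, this holds for every normal affine variety $X$ such that $\mathcal D(X)$ is simple.*

The model for this statement is a theorem of K. Smith [Sm]: an $F$-pure ring of positive characteristic is simple over its differential operators if and only if it is strongly $F$-regular. In characteristic zero, Van den Bergh [VdB] showed that weakly $\mathcal D$-simple varieties are Cohen–Macaulay.

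Log terminality was known under further hypotheses. Brenner, Jeffries and Núñez-Betancourt [BJN] assume dense $F$-pure type, a finitely generated anticanonical algebra and positive differential signature. Mallory [Ma] treats $\mathbb Q$-Gorenstein standard graded rings with an isolated singularity. The closest result is that of D. Kim [Ki], who assumes that $X$ is of log canonical type.

Theorem 1.1 has several applications. A normal weakly $\mathcal D$-simple variety has rational singularities and finite local fundamental groups, and all its divisorial algebras are finitely generated. A normal projective variety with a weakly $\mathcal D$-simple cone is of Fano type.

The proof is analytic and has five steps.

1. Suppose $\delta(f)=1$. We multiply an anticanonical volume form by $|f|^{2t}$ to make it integrable. It suffices to show that $t$ can always be lowered by a fixed amount.
2. The anticanonical model of $X$ is not known to exist. We replace it by Fujita approximations on which the exceptional divisors and the relative canonical divisor have small degree. This step depends on normality.
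3. On these we construct Kähler metrics whose volume forms are essentially the given one.
4. We equip the jet bundles with metrics of controlled mean curvature. As in the work of Bando and Siu [BS], holomorphic sections are then bounded and the curvature is square integrable.
5. The Chern connections split the jet sequences, with $L^2$-bounds. This bounds the jets of $f$ in terms of $f$. Since $\delta(f)=1$, a fixed negative power of $|f|$ is integrable.

The actual main Theorem 8.1 is more precise and applies to all normal affine varieties.

## 2. Admissible exponents

Varieties are irreducible and defined over $\mathbb C$. Up to Section 7, $X$ is a normal affine variety of dimension $d\ge2$ and $f\in\mathcal O(X)$ is non-zero.

A *system* is a finite family $s=(s_i)$ of sections of $-mK$ on the smooth part of $X$, not all zero, for some $m\ge1$. In local coordinates write $s_i=\tilde s_i\,(\partial_1\wedge\dots\wedge\partial_d)^m$. Then
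$$\mu_s=\Big(\sum_i|\tilde s_i|^2\Big)^{-1/m}|dz_1\wedge\dots\wedge dz_d|^2$$
is a well defined measure. It decreases when the system is enlarged. It changes by a bounded factor when all $s_i$ are raised to the same power.

**Definition:** A real number $t$ is *admissible* if there is a system $s$ such that $|f|^{2t}\mu_s$ has finite mass near every point of $X$.

Every number larger than an admissible one is admissible.

**2.1. Lemma.** *i) The following are equivalent: $X$ is of klt type; $X$ is covered by Zariski open subsets of klt type; $0$ is admissible.*

*ii) If $X_f$ is of klt type then some $t\ge0$ is admissible.*

*Proof:* Let $s$ be a single section and $\Gamma=\frac1m\operatorname{div}s$. Then $m(K_X+\Gamma)$ is principal, and the crepant pull-back of $\Gamma$ to a resolution is $\frac1m$ times the divisor of $s$ there. So $(X,\Gamma)$ is klt if and only if $\mu_s$ is locally finite. Every klt pair is locally of this form.

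Suppose $X_f$ is covered by open sets of klt type. Then it is covered by finitely many basic open sets $X_{g_i}$, each carrying a section $s_i$ with locally finite measure. After passing to powers and multiplying by powers of $g_i$, these sections form a system $s$ on $X$. On a log resolution, all non-integrable poles of $\mu_s$ lie over $f=0$. Hence large $t$ are admissible. This proves ii). For $f=1$ it shows that the second condition in i) implies the third.

Finally let $\mu_s$ be locally finite, where we may assume $m\ge2$. On a log resolution of the linear system spanned by the $s_i$, the fixed part has coefficients $<m$. By Bertini's theorem, a general member of this linear system defines a klt pair. ∎

Sections 3 to 7 are devoted to the following statement.

**2.2. Proposition.** *Assume $\delta(f)=1$ for some $\delta\in\mathcal D(X)$. Then there is $\gamma>0$ such that $t-\gamma$ is admissible for every admissible $t\ge0$.*

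## 3. A projective model

We write $dd^c=i\partial\bar\partial$. For a $\mathbb Q$-divisor $E$ on a projective manifold, $|s_E|$ is the norm of its canonical section for some smooth metric. If $\theta_E$ is the curvature of that metric then $dd^c\log|s_E|^2=-\theta_E$ outside $E$. Every smooth real $(1,1)$-form in $2\pi c_1(E)$ occurs as $\theta_E$.

Embed $X$ into an affine space so that $f$ is a coordinate. Let $\overline X$ be the normalization of the projective closure. Let $H$ be the pull-back of $\mathcal O(1)$, with the Fubini–Study metric and its curvature $\eta\ge0$. It has sections $x_0,x_1$ with
$$X=\{x_0\ne0\},\qquad f=x_1/x_0,\qquad |x_0|\le1.$$
These data are chosen once and for all. Now fix an admissible $t\ge0$.

**3.1. Lemma.** *There are a projective resolution $\pi:Y\to\overline X$ whose exceptional locus is a reduced divisor $D$, positive integers $a,b,t_0$, and a decomposition into $\mathbb Q$-divisors*
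$$N:=aH-K_Y+bD=A+Z$$
*with the following properties.*

*i) The support of $D+\operatorname{div}(x_0x_1)$ has simple normal crossings, and $-D_0$ is $\pi$-ample for some effective divisor $D_0$ supported on $D$.*

*ii) $A-H$ is ample, $Z$ is effective with support $D$, and $a\ge t+t_0$.*

*iii) All coefficients of $bD+t\operatorname{div}x_1+t_0\operatorname{div}x_0-Z$ are $>-1$.*

*iv) $\operatorname{vol}(N+D)=\operatorname{vol}(N)$.*

*Proof:* Take a system $s$ which makes $t$ admissible. For large $l$ its members extend to sections of the reflexive sheaf $\mathcal O(m(lH-K_{\overline X}))$. Enlarge $s$ so that it generates this sheaf.

By Hironaka's theorem there is a resolution $\pi$ for which the pull-back of this sheaf modulo torsion is invertible and $D+\operatorname{div}(x_0x_1)$ has simple normal crossing support. We can take $\pi$ to be a composition of blow-ups whose centers lie over a subset of codimension $\ge2$. Then i) holds.

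The pull-back is $\mathcal O(m(lH-K_Y-B))$ with an exceptional $\mathbb Q$-divisor $B$, and it is globally generated. Admissibility says that $t\operatorname{div}x_1-B$ has coefficients $>-1$ over $X$. Put $Z=B+bD+\alpha D_0$ with a small rational $\alpha>0$. Then ii) and iii) hold if we choose first $t_0$ and $b$, and then $a$, large enough.

For iv) fix a non-zero section $\kappa$ of $K_Y+cH$ for some $c$. Take $b$ at least as large as its order along each component of $D$. Let $s'$ be a section of $j(aH-K_Y)$ on $Y\setminus D$. Since $\overline X$ is normal, $s'\kappa^j$ extends to a section of $j(a+c)H$ on $\overline X$, hence on $Y$. So $s'$ is a section of $jN$. ∎

Put $U=Y\setminus D$. A smooth volume form $dv$ on $Y$ and a metric on $\mathcal O(D)$ determine a metric on $N$. Let $\theta$ be its curvature. Choose a Kähler form $\omega_0\in2\pi c_1(A)$ with $\omega_0\ge\eta$. For a suitable metric, the function $\rho=-\log|s_Z|^2$ satisfies
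$$\rho\ge1,\qquad \theta-dd^c\rho=\omega_0\quad\text{on }U.$$
It tends to $+\infty$ along $D$. Define
$$\mu_0=|x_1|^{2t}|x_0|^{2t_0}|s_D|^{2b}\,dv,\qquad \mu=e^\rho\mu_0 .$$
By iii) there is $\alpha\in(0,1]$ with
$$\mu\le C|s_D|^{2\alpha-2}\,dv.\tag{3.1}$$
Outside $D+\operatorname{div}(x_0x_1)$, the Ricci form of $\mu$ is
$$\operatorname{Ric}\mu=\omega_0-(a-t-t_0)\eta\le\omega_0.\tag{3.2}$$
Let $V$ be the largest non-positive $\theta$-plurisubharmonic ($\theta$-psh) function on $Y$. Then $-\rho\le V\le0$.

**3.2. Lemma.** *If $\int_Y e^{-V}|x_0|^2|f|^{-4\gamma}\mu_0<\infty$ then $t-\gamma$ is admissible.*

*Proof:* By (3.1), the measure $e^{-V}|s_D|^{-\alpha}\mu_0\le|s_D|^{-\alpha}\mu$ is finite. The Cauchy–Schwarz inequality gives
$$\int_Y e^{-V}|x_0|\,|f|^{-2\gamma}|s_D|^{-\alpha/2}\mu_0<\infty.\tag{3.3}$$

Let $G=c_1H-c_2D_0$ be sufficiently ample. Let $\mathcal I(mV)$ be the ideal of germs $g$ such that $|g|^2e^{-mV}$ is integrable. For every $m$, the sheaf $\mathcal O(mN+G)\otimes\mathcal I(mV)$ is generated by finitely many global sections $s_i$ ([Siu] Prop. 1). The Ohsawa–Takegoshi theorem implies $e^{mV}\le C\sum|s_i|^2$ ([De] Prop. 3.1).

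The $s_i$ restrict to a system $s$ on $X$. Over compact subsets of $X$ we have
$$\mu_s\le Ce^{-V}|s_D|^{2b}|s_{D_0}|^{-2c_2/m}dv.$$
For large $m$, (3.3) shows that $|f|^{2(t-\gamma)}\mu_s$ is locally finite. ∎

## 4. Fujita approximation

We need Fujita approximations of $N$ with control of the relative canonical divisor. The existence of approximations of this kind was conjectured by C. Li [Li]. To our knowledge a proof has been announced by Trusiani, and we claim no priority for this section. We give a direct argument for the case at hand.

Let $\mathfrak b_m$ be the base ideal of $|mN|$.

**4.1. Lemma.** *There is an integer $c>0$, with $cZ$ integral, which has the following property. If $z$ is a local equation of $cZ$ and $\xi$ is a local vector field on $Y$, then $z^2\xi(\mathfrak b_m)\subseteq\mathfrak b_m$ for all $m>c$.*

*Proof:* Let $c$ be large and divisible. The asymptotic multiplier ideals $\mathcal J(\|jN\|)$ decrease with $j$ and contain $\mathfrak b_j$. Moreover, $\mathcal O(jN+cA)\otimes\mathcal J(\|jN\|)$ is globally generated for all $j\ge1$ ([La] Thm. 11.1.8, Cor. 11.2.13). With $j=m-c$ we obtain
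$$z\,\mathfrak b_{m+c}\subseteq z\,\mathcal J(\|jN\|)\subseteq\mathfrak b_m.$$

Let $\mathcal A$ be the sheaf of differential operators of order $\le1$ on $\mathcal O(N)$. It acts on every $\mathcal O(mN)$ by the Leibniz rule. We may assume that $\mathcal A\otimes\mathcal O(cA)$ is globally generated. Each of its global sections gives a map
$$H^0(mN)\to H^0(mN+cA)\subseteq H^0((m+c)N).$$
In local trivializations, $\xi$ is an $\mathcal O$-linear combination of such sections. Hence $z\,\xi(s)\in\mathfrak b_{m+c}$ for all $s\in H^0(mN)$. Combine the two inclusions. ∎

**4.2. Proposition.** *For every $n\ge1$ there are a projective manifold $Y'$, a birational morphism $\tau:Y'\to Y$ which is an isomorphism over $U$, and a decomposition $\tau^*N=M+F$ into $\mathbb Q$-divisors such that:*

*i) The support of $\tau^*(D+\operatorname{div}(x_0x_1))$ has simple normal crossings.*

*ii) $M$ is ample, $F$ is effective, and $\tau^*Z-F$ is effective with support $\tau^{-1}(D)$.*

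*iii) $(K_{Y'/Y}+\tau^*D)\cdot M^{d-1}<1/n$.*

*iv) $M^d\ge A^d$, and the numbers $(\tau^*A)^i\cdot M^{d-i}$ are bounded independently of $n$.*

*Proof:* Fix an ample divisor $A'$ such that $A'-N$ is effective. Suppose $\tau^*N=M+F$ with $M$ nef and $F$ effective. An intersection number of nef classes does not decrease when a factor $M$ is replaced by $\tau^*A'$. So the intersection numbers of $M$ with fixed nef divisors from $Y$ are bounded independently of $\tau$ and $M$. In the same way, ii) implies $M^d\ge A^d$. This settles iv).

Choose a rational $\lambda>0$ such that $A+\lambda Z$ is ample, and let $m$ be large and divisible. Let $\tau:Y_m\to Y$ be a log resolution of $\mathfrak b_m$ which is an isomorphism over $U$ and satisfies i). Write
$$\mathfrak b_m\mathcal O_{Y_m}=\mathcal O(-mF_m),\qquad M_m=\tau^*N-F_m.$$
Then $M_m$ is nef and $F_m\le(1-\lambda)\tau^*Z$. By Fujita's theorem, $M_m^d\to\operatorname{vol}N$ along a sequence of such $m$ ([La] Thm. 11.4.11).

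Next we use the orthogonality argument of [BDPP]. Write $D=A_1-A_2$ with $A_1,A_2$ ample. For nef classes $P,Q$ one has $\operatorname{vol}(P-Q)\ge P^d-dP^{d-1}Q$ ([La] Thm. 2.2.15, Ex. 2.2.33). Apply this to $P=M_m+r\tau^*A_1$ and $Q=r\tau^*A_2$ with $0<r\le1$. Together with Lemma 3.1 iv) we get
$$\operatorname{vol}N\ \ge\ \operatorname{vol}(M_m+r\tau^*D)\ \ge\ M_m^d+dr\,\tau^*D\cdot M_m^{d-1}-Cr^2,$$
where $C$ is independent of $m$ and $r$. Hence $\tau^*D\cdot M_m^{d-1}\to0$.

Now let $E\subset Y_m$ be a prime divisor with $E\cdot M_m^{d-1}>0$. The class $M_m$ comes from the normalized blow-up of $\mathfrak b_m$, so $E$ is a divisor on that variety as well. Take local coordinates on $Y$ at a general point of $\tau(E)$. By Lemma 4.1 the vector fields $z^2\partial_i$ lift to the blow-up of $\mathfrak b_m$. By [Se] they lift to its normalization.

Thus $z^{2d}\partial_1\wedge\dots\wedge\partial_d$ is regular at the generic point of $E$. This means $\operatorname{ord}_EK_{Y_m/Y}\le2d\operatorname{ord}_Ez$. Therefore
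$$K_{Y_m/Y}\cdot M_m^{d-1}\le2dc\;\tau^*Z\cdot M_m^{d-1}\to0 .$$

So iii) holds for $M_m$ if $m$ is large. Choose an effective $\tau$-exceptional $\mathbb Q$-divisor $E_0$ such that $\tau^*A-E_0$ is ample. Then $M=(1-r)M_m+r(\tau^*A-E_0)$ satisfies ii) and iii) for small rational $r>0$. ∎

## 5. Kähler metrics

We use two existence theorems on a compact Kähler manifold $(Y',\omega')$.

**(MA)** Let $\beta>0$ and let $\mu'\neq0$ be a positive measure with density in $L^q$, $q>1$. Then $(\omega'+dd^cu)^d=e^{\beta u}\mu'$ has a unique continuous $\omega'$-psh solution ([Ko], [EGZ]). The solutions converge uniformly if the densities converge in $L^q$ to a non-zero limit [GLZ]. If $\mu'$ is a smooth volume form then $u$ is smooth and $\omega'+dd^cu$ is Kähler ([Au], [Ya]).

**(KW)** Let $P,Q$ be smooth functions with $P\ge0$, $P\not\equiv0$ and $\int Q>0$. Then $\Delta v=Pe^v-Q$ has a smooth solution ([KW], see also [Bra]).

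For the comparison principle and the other basic facts of pluripotential theory see [GZ].

In the next statement all objects depend on $n$, but we omit this from the notation. We write $\Lambda$ for the trace with respect to $\omega$ and $\Delta=\Lambda dd^c$. **From now on all estimates are meant for large $n$, and $C$ denotes constants which are independent of $n$.** They may depend on $t$.

**5.1. Proposition.** *For every large $n$ there are $\tau:Y'\to Y$ as in Proposition 4.2, a Kähler form $\omega$ on $Y'$, smooth functions $\psi,\zeta$ on $U$, and smooth functions $\nu,\chi\ge0$ on $Y'$ such that:*

*i) $\omega+dd^c\psi=\omega_0$, $\ \psi$ tends to $-\infty$ along $D$, and $-\rho-V-C\le\psi\le0$.*

*ii) $|\zeta|\le C$ and $\Delta\zeta\ge\rho^2-C$.*

*iii) $C^{-1}\mu\le\omega^d\le e^{C\rho}\omega_0^d$ on $\{\rho\le n\}$.*

*iv) $\int\rho^2\omega^d\le C$ and $\int\omega_0^i\wedge\omega^{d-i}\le C$ for all $i$.*

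*v) $\operatorname{Ric}\omega\le2\omega_0+\nu\omega$.*

*vi) $\chi=|s_B|^2$ for a smooth metric on $B=K_{Y'/Y}+\tau^*D$. Moreover $\chi\le1$, $\ \Delta\log\chi\ge\nu-1$ on $U$, and $\int(1-\chi)\,\omega^d\to0$ as $n\to\infty$.*

*Proof:* *Step 1: a conical metric.* Let $\kappa$ be a small positive multiple of $\sum_i|s_{D_i}|^\alpha$, where the $D_i$ are the components of $D$. We have
$$dd^c|s_{D_i}|^\alpha=\tfrac{\alpha^2}4|s_{D_i}|^{\alpha-2}\,i\nabla s_{D_i}\wedge\overline{\nabla s_{D_i}}-\tfrac\alpha2|s_{D_i}|^\alpha\theta_{D_i}.$$
So $\Theta=\omega_0+dd^c\kappa$ is Kähler on $U$, and $\Theta^d\ge C^{-1}|s_D|^{\alpha-2}dv$. By (3.1) there is $\beta\in(0,1]$ with
$$e^{2\beta\rho}\mu\le C\,\Theta^d,\qquad\int e^{2\beta\rho}\mu<\infty.\tag{5.1}$$

*Step 2: a singular equation.* Take $\tau,M,F$ from Proposition 4.2 and put $D'=\tau^{-1}(D)$. Choose a Kähler form $\omega'\in2\pi c_1(M)$ and $\varphi_F=\log|s_F|^2$ with $\theta+dd^c\varphi_F=\omega'$ on $U$. The measure $\mu'=e^{\beta(\varphi_F+\rho)}\mu$ is finite by (5.1). It has the form
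$$\mu'=\prod_j|y_j|^{2a_j}\,dv'.$$
Here $dv'$ is a smooth volume form, and the $y_j$ are the canonical sections of the components $E_j$ of $\tau^*(D+\operatorname{div}(x_0x_1))$. All $a_j$ are $>-1$, and $a_j\ge0$ unless $E_j\subseteq D'$.

Let $u_0$ be the solution of (MA) for $\mu'$ and put $\varphi=\varphi_F+u_0$. We claim
$$-\rho-C\le\varphi\le V+C.\tag{5.2}$$
The function $\varphi$ is bounded above, so it extends to a $\theta$-psh function on $Y$. It satisfies $\int e^{\beta\varphi}\mu\le\int\omega'^d\le C$. The $\theta$-psh functions with supremum $0$ form a compact subset of $L^1(Y)$, on which $\varphi'\mapsto\int e^{\beta\varphi'}\mu$ is continuous and positive. Hence $\sup\varphi\le C$, which gives the upper bound.

For the lower bound put $\phi=\kappa-\rho-\varphi_F-C_1$. Then $\omega'+dd^c\phi=\Theta$ on $U$, and $\phi\to-\infty$ along $D'$. For large $C_1$, independent of $n$,
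$$e^{\beta\phi}\mu'=e^{\beta(\kappa-C_1)}\mu\le\tfrac12\Theta^d.$$
The open set $O=\{u_0<\phi\}$ is relatively compact in $U$. The comparison principle gives
$$\int_O\Theta^d\le\int_Oe^{\beta u_0}\mu'\le\tfrac12\int_O\Theta^d.$$
So $O$ is empty, and (5.2) is proved.

*Step 3: smoothing.* As in [Gu] put $\mu'_\varepsilon=\prod(|y_j|^2+\varepsilon)^{a_j}dv'$. Let $u_\varepsilon$ be the solution of (MA) for $\mu'_\varepsilon$. Then $u_\varepsilon\to u_0$ uniformly. We take
$$\omega=\omega'+dd^cu_\varepsilon,\qquad\psi=-\rho-\varphi_F-u_\varepsilon-C_2,$$
where $\varepsilon$ is small depending on $n$. For suitable $C_2$, (5.2) gives i).

By (5.2), the measure $e^{\beta u_0}\mu'$ lies between $C^{-1}\mu$ and $Ce^{\beta\rho}\mu$. Together with (5.1) and Proposition 4.2 iv), this gives iv) for small $\varepsilon$.

On any given compact set $U_0\subset U$, the densities of $\mu'_\varepsilon$ converge uniformly, and $\mu'_\varepsilon\ge\mu'/2$ for small $\varepsilon$. Thus, for small $\varepsilon$,
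$$C^{-1}\mu\le\omega^d\le Ce^{-\beta\rho}\Theta^d\quad\text{on }U_0,\tag{5.3}$$
with $C$ independent of $U_0$. This gives iii).

*Step 4: the function $\zeta$.* There is $\alpha'\in(0,1]$ with $\omega^d\le C'|s_{D'}|^{2\alpha'-2}dv'$. Here $\alpha'$ and $C'$ depend on $n$ but not on $\varepsilon$. Step 1, applied to $(Y',D',\omega')$, gives a bounded function $\kappa'$ and a Kähler form $\Theta'=\omega'+dd^c\kappa'$ on $U$. By the inequality of the means,
$$\Lambda\Theta'\ge(\Theta'^d/\omega^d)^{1/d}\ge c'|s_{D'}|^{-\alpha'/d},$$
with $c'>0$ independent of $\varepsilon$.

Choose $r\in(0,1]$, independent of $\varepsilon$, such that $\zeta_1=r(\kappa'-u_\varepsilon)$ satisfies $|\zeta_1|\le1$. Then $\Delta\zeta_1=r(\Lambda\Theta'-d)$ is $\ge-d$ on $U$. It is $\ge\rho^2$ outside a compact set $U_0\subset U$ which does not depend on $\varepsilon$.

Take $\varepsilon$ so small that (5.3) holds on this set. Then $\Lambda\Theta\ge C^{-1}e^{\beta\rho/d}$ on $U_0$. Put $\beta'=\beta/(2d)$ and $\zeta_2=e^{\beta'(\psi+\kappa)}$. By i) we have $C^{-1}e^{-\beta'\rho}\le\zeta_2\le C$ and
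$$\Delta\zeta_2\ge\beta'\zeta_2(\Lambda\Theta-d).$$
The right side is $\ge-C$ on $U$, and it is $\ge C^{-1}e^{\beta'\rho}-C$ on $U_0$. So $\zeta=\zeta_1+C_3\zeta_2$ satisfies ii) for large $C_3$.

*Step 5: the Ricci form.* Outside $E_j$ we have
$$dd^c\log\big(1+\varepsilon|y_j|^{-2}\big)=\sigma_j+g_j\theta_{E_j},$$
where
$$\sigma_j=\frac{\varepsilon\,i\nabla y_j\wedge\overline{\nabla y_j}}{(|y_j|^2+\varepsilon)^2}\ge0,\qquad g_j=\frac{\varepsilon}{|y_j|^2+\varepsilon}.$$
The form $\sigma_j+g_j\theta_{E_j}$ is smooth on $Y'$ and represents $2\pi c_1(E_j)$. The equation for $u_\varepsilon$ gives
$$\operatorname{Ric}\omega=\operatorname{Ric}\mu+\beta(\omega_0-\omega)-\sum_ja_j(\sigma_j+g_j\theta_{E_j}).$$
Choose $C'$ with $-a_j\theta_{E_j}\le C'\omega'$ for all $j$. By (3.2), v) holds with
$$\nu=\Lambda\Big(\sum_{a_j<0}\sigma_j+C'\sum_jg_j\,\omega'\Big).$$

As $\varepsilon\to0$, the measures $\omega'\wedge\omega^{d-1}$ converge weakly to $\omega'\wedge(\omega'+dd^cu_0)^{d-1}$, which puts no mass on divisors. The functions $g_j$ decrease to $0$ outside $E_j$. Hence $\int g_j\,\omega'\wedge\omega^{d-1}\to0$, and
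$$\lim_{\varepsilon\to0}\int\nu\,\omega^d=d(2\pi)^d\sum_{a_j<0}E_j\cdot M^{d-1}\le d(2\pi)^d\,\tau^*D\cdot M^{d-1}.$$
So we may fix $\varepsilon$ such that also $\int\nu\,\omega^d\le C/n$.

*Step 6: the function $\chi$.* Take any metric on $B$. By Step 5 and Proposition 4.2 iii),
$$\int(\nu+\Lambda\theta_B)\,\omega^d\le C/n,$$
whereas $\int\omega^d$ is bounded below by a positive constant. For large $n$ we can therefore apply (KW) with $P=|s_B|^2$ and $Q=1-\nu-\Lambda\theta_B$. Then $\chi=Pe^v$ satisfies
$$\Delta\log\chi=\chi-1+\nu\quad\text{on }U.$$
At a maximum of $\chi$ this gives $\chi\le1$. Integrating the equation for $v$ gives $\int(1-\chi)\,\omega^d\le C/n$. ∎

We shall often use that i) implies $\psi\ge-C\rho$ and $\Delta\psi=\Lambda\omega_0-d$. Integrals without a specified measure are taken with respect to $\omega^d$.

The function $\zeta$ turns estimates on compact subsets of $U$ into global ones.

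**5.2. Lemma.** *For every $C_1$ there is $C_2$, independent of $n$, with the following properties.*

*i) Let $u:U\to[-\infty,\infty)$ be continuous, bounded above, and smooth where it is finite. If $u\le C_1\rho$ and $\Delta u\ge-C_1\rho$, then $u\le C_2$.*

*ii) Let $s$ be a bounded smooth section of a Hermitian holomorphic bundle on $U$ whose curvature $R$ satisfies $\Lambda R\le C_1\rho$. Then*
$$\int|s|^2\le C_2\int|\bar\partial s|^2+C_2\int_{\rho\le C_2}|s|^2.$$

The bounds implicit in "bounded above" and "bounded" may depend on $n$. Curvature is normalized so that $R=-dd^c\log h$ for a metric $h$ on a line bundle.

*Proof:* i) We may assume $u\not\equiv-\infty$. For $0<r\le1$, the function $u+\zeta+r\psi$ attains its maximum in $U$. At that point $0\ge\rho^2-C_1\rho-C$. So $\rho$, and hence $u$, is bounded there independently of $n$ and $r$. Now let $r\to0$.

ii) If $s$ has compact support, the Bochner–Kodaira identity reads
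$$\int|\nabla^{1,0}s|^2=\int|\bar\partial s|^2+\int\langle\Lambda R\,s,s\rangle.$$
Apply it after multiplying the metric by $e^\zeta$, which replaces $\Lambda R$ by $\Lambda R-\Delta\zeta$. We get
$$\int e^\zeta(\rho^2-C_1\rho-C)|s|^2\le\int e^\zeta|\bar\partial s|^2,$$
and the claim follows in this case. A divisor has capacity zero, so there are cut-off functions $\xi_i\to1$ with compact support in $U$ and $\int|\bar\partial\xi_i|^2\to0$. For general $s$ apply the result to $\xi_is$. ∎

## 6. Metrics on vector bundles

Let $\mathcal E$ be a vector bundle on $Y$ with a fixed smooth metric $h_0$. Then $|\Lambda R_{h_0}|\le C\Lambda\omega_0$. For any metric, the Chern connection $\nabla$ and a holomorphic section $s$ satisfy
$$\Delta|s|^2=|\nabla s|^2-\langle\Lambda R\,s,s\rangle,\qquad\Delta\log|s|^2\ge-\frac{\langle\Lambda R\,s,s\rangle}{|s|^2}.\tag{6.1}$$
Differential forms are measured by $\omega$ unless stated otherwise.

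**Definition:** A choice, for each large $n$, of a smooth metric $h$ on $\tau^*\mathcal E$ is an *adapted metric* if
$$e^{-C\rho}h_0\le h\le e^{C\rho}h_0\qquad\text{and}\qquad|\Lambda R_h|\le C\rho .$$

Duals, sums, tensor products, and symmetric and exterior powers of adapted metrics are adapted.

**6.1. Lemma.** *Every vector bundle on $Y$ has an adapted metric.*

*Proof:* On a compact Kähler manifold, the perturbed Hermite–Einstein equation
$$\Lambda R_h+\log(h_0^{-1}h)=0$$
has a smooth solution for every holomorphic bundle, stable or not. This is due to Uhlenbeck and Yau [UY]; for an arbitrary reference metric $h_0$ see also [LZZ]. (The constant term which appears there is removed by rescaling $h$.)

Let $h$ be the solution on $(Y',\omega)$ and put $G=h_0^{-1}h$. The identity $(\mathcal E,h_0)\to(\mathcal E,h)$ has squared norm $\operatorname{tr}G$. So (6.1) gives
$$\Delta\log\operatorname{tr}G\ \ge\ \frac{\operatorname{tr}(G\log G)}{\operatorname{tr}G}-C_1\Lambda\omega_0\ \ge\ \log\operatorname{tr}G-\log\operatorname{rk}\mathcal E-C_1\Lambda\omega_0.$$
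Following Tsuji [Ts], consider the maximum of $\log\operatorname{tr}G+C_1\psi$. It is attained in $U$, and there $\log\operatorname{tr}G\le C$. Hence $\log\operatorname{tr}G\le C-C_1\psi\le C\rho$ everywhere.

The dual metric solves the same equation on $\mathcal E^*$, so the same bound holds for $G^{-1}$. Thus $|\Lambda R_h|=|\log G|\le C\rho$. ∎

**6.2. Lemma.** *Let $h$ be an adapted metric on $\mathcal E$, and let $\nabla^0$ be the Chern connection of $h_0$.*

*i) $\int|R_h|^2\le C$.*

*ii) For every compact $U_0\subset U$, the integral $\int_{U_0}|\nabla-\nabla^0|^2$ is bounded independently of $n$.*

*iii) If $s\in H^0(Y,\mathcal E(lD))$ with $l\ge0$, then $\chi^l|s|_h^2\le C$. In particular, regular sections are bounded independently of $n$.*

*iv) If $0\ne s\in H^0(Y,\mathcal E)$ then $\int|\nabla s|_h^2/|s|_h\le C$.*

*Proof:* i) Pointwise we have
$$\big(|\Lambda R_h|^2-|R_h|^2\big)\,\omega^d=d(d-1)\operatorname{tr}(R_h\wedge R_h)\wedge\omega^{d-2}.$$
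By Chern–Weil theory, the integral of the right side can be computed with $h_0$. So its absolute value is at most $C\int\omega_0^2\wedge\omega^{d-2}$. Now use Proposition 5.1 iv).

ii) The identity $I:(\mathcal E,h_0)\to(\mathcal E,h)$ has covariant derivative $\nabla I=\nabla-\nabla^0$. By (6.1),
$$\Delta\log(1+|I|^2)\ge\frac{|\nabla I|^2}{(1+|I|^2)^2}-C\rho-C\Lambda\omega_0.$$
Integrate over $Y'$, and use that $h$ and $h_0$ are uniformly equivalent on $U_0$.

iii) The function $u=\log(\chi^l|s|_h^2)$ is bounded above because $B\ge\tau^*D$. It satisfies $u\le C\rho$ and $\Delta u\ge-l-C\rho$. Apply Lemma 5.2 i).

iv) Put $w=(|s|^2+r)^{1/2}$ with $r>0$. By (6.1) and iii),
$$\Delta w\ge\frac{|\nabla s|^2}{4w}-C\rho.$$
Integrate over $Y'$ and let $r\to0$. ∎

We now compare adapted metrics with the metrics we started from. Define
$$W=\chi e^{2\psi}\le1.$$
Let $\iota$ be the identity of the cotangent bundle of $U$. Its source carries the metric induced by $\omega$, and its target carries an adapted metric on $\Omega_Y$. It will be essential that the exponents of $e^\psi$ in the next lemma do not depend on $t$.

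**6.3. Lemma.** *i) $W|\iota|^2\le C$.*

*ii) An adapted metric $h$ on $H$ satisfies $h\ge C^{-1}e^\psi h_0$, where $h_0$ is the Fubini–Study metric.*

*Proof:* i) This is a form of the Aubin–Yau second order estimate. The map $\iota$ is the inverse of $\tau^*\Omega_Y\to\Omega_{Y'}$. So its poles are bounded by $K_{Y'/Y}$, and $\chi|\iota|^2$ is bounded for each $n$.

The mean curvature of the tangent bundle of $(Y',\omega)$ is the Ricci endomorphism. By Proposition 5.1 v), its eigenvalues are at most $2\Lambda\omega_0+\nu$. On the other hand,
$$\Delta\log W\ge2\Lambda\omega_0+\nu-2d-1.\tag{6.2}$$
So (6.1) gives $\Delta\log(W|\iota|^2)\ge-C\rho$. By Lemma 5.2 i) it remains to show $\log(W|\iota|^2)\le C\rho$.

For this we may replace the adapted metric by the one induced by $\omega_0$. Then $|\iota|^2$ becomes $\operatorname{tr}_{\omega_0}\omega$, and the same computation gives
$$\Delta\log(W\operatorname{tr}_{\omega_0}\omega)\ge-C-C_1\Lambda\omega_0.$$
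The function $u=\log(W\operatorname{tr}_{\omega_0}\omega)+(C_1+1)\psi+\zeta$ attains its maximum in $U$. At that point $\Lambda\omega_0+\rho^2\le C$. By Proposition 5.1 iii) we have there
$$\operatorname{tr}_{\omega_0}\omega\le(\omega^d/\omega_0^d)(\Lambda\omega_0)^{d-1}\le C.$$
Hence $u\le C$ on $U$, which is the required bound.

ii) Put $u=\log(h_0/h)+\psi$. Since $\eta\le\omega_0$,
$$\Delta u=\Lambda R_h-\Lambda\eta+\Lambda\omega_0-d\ge-C\rho.$$
Also $u\le C\rho$. Apply Lemma 5.2 i). ∎

## 7. Jets

Let $k\ge1$ bound the order of $\delta$. Let $P_j$ be the bundle of $j$-jets of $H$ on $Y$, and write $J^js$ for the jet of a section $s$. With $S_j=S^j\Omega_Y\otimes H$ there are exact sequences
$$0\to S_{j+1}\to P_{j+1}\xrightarrow{\ p_j\ }P_j\to0.$$
Choose adapted metrics on $\Omega_Y$ and on $P_0=H,P_1,\dots,P_k$. No compatibility between them is required. All bundles constructed from these carry the induced metrics.

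The Chern connection of $P_j$ defines a smooth bundle map on $U$,
$$\lambda_j:P_{j+1}\to\Omega_Y\otimes P_j,\qquad\lambda_j(J^{j+1}s)=\iota\big(\nabla J^js\big),$$
where $s$ runs through the local holomorphic sections of $H$.

**7.1. Lemma.** *For $0\le j<k$ we have $\int W|\lambda_j|^2\le C$.*

*Proof:* Let $\lambda_j^0$ be the analogous map for a fixed metric on $P_j$. It is smooth on $Y$, and
$$\lambda_j=\lambda_j^0+\iota(\nabla-\nabla^0)\circ p_j .$$
By Lemma 6.2 iii) we have $|p_j|\le C$. So Lemma 6.3 i) shows that $W|\lambda_j|^2$ is bounded for each $n$. Together with Lemma 6.2 ii), it shows that the integral of $W|\lambda_j|^2$ over any compact subset of $U$ is bounded independently of $n$.

Up to a constant factor, $\bar\partial\lambda_j$ equals $R\circ p_j$, where $R$ is the curvature of $P_j$ and $\iota$ is applied to its $(1,0)$-factor. Therefore
$$\int W|\bar\partial\lambda_j|^2\le C\int W|\iota|^2|R|^2\le C$$
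by Lemmas 6.3 i) and 6.2 i).

Now multiply the metric of $\operatorname{Hom}(P_{j+1},\Omega_Y\otimes P_j)$ by $W$. By (6.2), the mean curvature stays $\le C\rho$. The claim follows from Lemma 5.2 ii). ∎

Put $e_j=J^jx_1\in H^0(Y,P_j)$. Almost everywhere define $\Phi\ge1$ by
$$\Phi^2=1+\sum_{j<k}\Big(W|\lambda_j|^2+\frac{|\nabla e_j|^2}{|e_j|}\Big).$$
By Lemmas 7.1 and 6.2 iv),
$$\int\Phi^2\le C.\tag{7.1}$$

**7.2. Lemma.** *Put $q=2k\binom{d+k}{d}+2$. Then, almost everywhere,*
$$|e_k|\le C\,(\Phi W^{-1/2})^{q}\,|f|^{2^{-k}}.$$

*Proof:* Put $Q=\Phi W^{-1/2}\ge1$. Then
$$|\lambda_j|\le Q,\qquad|\iota|\le CQ,\qquad|\nabla e_j|\le Q|e_j|^{1/2},\qquad|e_j|\le C.$$
Define smooth maps $r_j:P_j\to S_j$ on $U$ by $r_0=\operatorname{id}$ and
$$r_{j+1}=\tfrac1{j+1}\operatorname{mult}\circ(1\otimes r_j)\circ\lambda_j,$$
where $\operatorname{mult}:\Omega_Y\otimes S_j\to S_{j+1}$ is multiplication. Then $|r_j|\le CQ^j$.

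The restriction of $\lambda_j$ to $S_{j+1}$ does not depend on the connection: it maps a homogeneous polynomial to its differential. By Euler's formula and induction, $r_j$ is the identity on $S_j$. Hence
$$T_j=(r_{j+1},p_j):P_{j+1}\to S_{j+1}\oplus P_j$$
is an isomorphism. Its determinant is the canonical isomorphism $\det P_{j+1}\cong\det S_{j+1}\otimes\det P_j$.

The inverse of this isomorphism is a regular section on $Y$ which does not depend on $n$. So Lemma 6.2 iii) gives $|\det T_j|\ge C^{-1}$. Put $r=\operatorname{rk}P_k=\binom{d+k}d$. Since $|T_j|\le CQ^k$, Cramer's rule gives
$$|T_j^{-1}|\le CQ^{k(r-1)}.$$

On the other hand, for $j<k$,
$$|T_je_{j+1}|\le C|r_j|\,|\iota|\,|\nabla e_j|+|e_j|\le CQ^{k+1}|e_j|^{1/2}.$$
Thus $|e_{j+1}|\le CQ^{kr+1}|e_j|^{1/2}$. By iteration, $|e_k|\le CQ^q|e_0|^{2^{-k}}$. Finally $e_0=fx_0$, and $x_0$ is bounded in the adapted metric. ∎

*Proof of Proposition 2.2:* For large $l$, the map $s\mapsto x_0^l\,\delta(s/x_0)$ is a regular differential operator from $H$ to $lH$ on the smooth part of $\overline X$. Fix such an $l$. It does not depend on $t$. Put
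$$\gamma=\frac{1}{2^{k+1}(l+2q)}.$$

Let $t\ge0$ be admissible, and carry out the constructions above. Our operator is a linear map $P_k\to\mathcal O(lH)$ on $U$ which sends $e_k$ to $x_0^l$. It has poles of some order $l'$ along $D$, independent of $n$. Lemmas 6.2 iii) and 6.3 ii) give
$$\chi^{l'}e^{l\psi}|x_0|^{2l}\le C|e_k|^2,$$
where $|x_0|$ is the Fubini–Study norm. With Lemma 7.2 we obtain
$$\chi^{l'+q}\,e^{(l+2q)\psi}\,|x_0|^{2l}\,|f|^{-2^{1-k}}\le C\,\Phi^{2q}.$$
Take the root of order $l+2q$. Since $\chi\le1$, $|x_0|\le1$ and $\Phi\ge1$, this yields
$$\chi^{l'+q}\,e^{\psi}\,|x_0|^2|f|^{-4\gamma}\le C\,\Phi^2.$$

Let $U_0$ be a compact subset of $U\setminus\{x_0x_1=0\}$. For large $n$, Proposition 5.1 i) and iii) give $e^\psi\omega^d\ge C^{-1}e^{-V}\mu_0$ on $U_0$. So (7.1) implies
$$\int_{U_0}\chi^{l'+q}\,e^{-V}|x_0|^2|f|^{-4\gamma}\,\mu_0\le C,$$
with $C$ independent of $n$ and $U_0$.

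By Proposition 5.1 iii) and vi), $\chi\to1$ in $L^1(U_0,\mu_0)$ as $n\to\infty$. The remaining factors are bounded on $U_0$ and independent of $n$. Hence the inequality also holds without $\chi$. Exhausting by compact sets gives
$$\int_Ye^{-V}|x_0|^2|f|^{-4\gamma}\mu_0<\infty.$$
By Lemma 3.2, $t-\gamma$ is admissible. ∎

## 8. The main theorem and its applications

For a normal variety $X$, let $X^{\rm nk}$ be the closed set of points which have no Zariski neighborhood of klt type.

**8.1. Theorem.** *Let $X$ be a normal affine variety. Then the ideal of all functions vanishing on $X^{\rm nk}$ is stable under $\mathcal D(X)$.*

*Proof:* We may assume $\dim X\ge2$. Let $f\ne0$ vanish on $X^{\rm nk}$ and let $g=\delta(f)\ne0$. On $X'=X_g$, the operator $g^{-1}\delta$ maps $f$ to $1$.

By Lemma 2.1, $X'_f$ is of klt type and $X'$ has an admissible exponent. Finitely many applications of Proposition 2.2 produce a negative admissible exponent. So $0$ is admissible, and $X'$ is of klt type. This means that $g$ vanishes on $X^{\rm nk}$. ∎

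*Proof of Theorem 1.1:* The ideal of $X^{\rm nk}$ is non-zero. If $X$ is weakly $\mathcal D$-simple, it is therefore the unit ideal, and Lemma 2.1 i) applies.

Now let $\mathcal D(X)$ be simple and let $I\neq0$ be a submodule of $\mathcal O(X)$. The annihilator of $\mathcal O(X)/I$ is a two-sided ideal containing $I$. Hence $I=\mathcal O(X)$. ∎

**8.2. Corollary.** *Let $X$ be normal and weakly $\mathcal D$-simple.*

*i) $X$ has rational singularities.*

*ii) For every Weil divisor $E$, the algebra $\bigoplus_{m\ge0}H^0(X,mE)$ is finitely generated.*

*iii) Every point has arbitrarily small analytic neighborhoods whose smooth part has finite fundamental group.*

*iv) $X$ is of strongly $F$-regular type.*

*Proof:* Varieties of klt type have these properties by [KM] Thm. 5.22, [BCHM], [Br] and [Ta], respectively. ∎

Without normality we obtain the following.

**8.3. Corollary.** *The normalization $\tilde X$ of a weakly $\mathcal D$-simple variety $X$ is of klt type.*

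*Proof:* Fix $c\ne0$ in the conductor. For $0\ne g\in\mathcal O(\tilde X)$ there is $\delta\in\mathcal D(X)$ with $\delta(cg)=1$. Since $\delta\circ c\in\mathcal D(\tilde X)$, the variety $\tilde X$ is weakly $\mathcal D$-simple. ∎

Next we return to the setting of [Kn], where "$\mathcal D$-simple" means that $\mathcal D(X)$ is simple and has a finitely generated associated graded algebra.

**8.4. Corollary.** *Let $X$ be normal and $\mathcal D$-simple, and let $\mathcal A\subseteq\mathcal D(X)$ be graded cofinite. Then $X$ and $X_0=\operatorname{Spec}(\mathcal A\cap\mathcal O(X))$ are of klt type.*

*Proof:* By [Kn] Thms. 7.1 and 4.2, $X_0$ is normal and $\mathcal D(X_0)$ is simple. ∎

Mallory [Ma] showed that a projective manifold with a weakly $\mathcal D$-simple cone is Fano, provided the polarization is proportional to the canonical class. The general statement is as follows.

**8.5. Theorem.** *Let $T$ be a normal projective variety and $L$ an ample line bundle. Assume that $X=\operatorname{Spec}\bigoplus_{j\ge0}H^0(T,jL)$ is weakly $\mathcal D$-simple. Then $T$ is of Fano type, i.e., there is a klt pair $(T,\Gamma)$ with $-(K_T+\Gamma)$ ample.*

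*Proof:* We may assume $\dim T\ge1$. By Theorem 1.1 there is a system on $X$ with locally finite measure. We may replace its members by their homogeneous components. These are sections $s_i\in H^0(T,-mK_T+n_iL)$.

Choose a metric on $L$, and let $e^x$ be the corresponding norm on the punctured cone. A log resolution of $X$ shows that the measure stays finite near the vertex after multiplication by $e^{-2\varepsilon x}$, for a small rational $\varepsilon>0$. Put $n_i'=n_i+m\varepsilon$. In local trivializations on $T$, the function
$$\int_{-\infty}^0\exp\Big(-\tfrac2m\max_i\big(\log|s_i|+n_i'x\big)\Big)\,dx$$
is then the density of a finite measure.

The maximum is uniformly Lipschitz in $x$. So this density is at least a constant times $e^{-2u/m}$, where $u$ is the infimum of that maximum over $x\le0$. By linear programming duality,
$$u=\max\Big\{\sum c_i\log|s_i|\ :\ c_i\ge0,\ \sum c_i=1,\ \sum c_in'_i\le0\Big\}.$$

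It suffices to let $(c_i)$ run through the finitely many vertices of this rational polytope. For each of them, a power of $\prod s_i^{c_i}$ is a section of a multiple of $-K_T-\varepsilon'L$ with $\varepsilon'\ge\varepsilon$. Pass to further powers and multiply by generators of suitable multiples of $L$. We obtain finitely many sections of one multiple of $-(K_T+\varepsilon L)$ whose associated measure is finite.

As in Lemma 2.1, a general linear combination defines a klt pair $(T,\Gamma)$ with $-(K_T+\Gamma)\sim_{\mathbb Q}\varepsilon L$. ∎

**Final remark:** Normality cannot be dropped from Theorem 1.1, since a cuspidal curve has a simple ring of differential operators [SS].

Characteristic zero is needed as well. Over an algebraically closed field of characteristic $p$, consider the normal surface $z^p=x^a+y^a$ with $a\ge5$ prime to $p$. It is Gorenstein and not klt. Its coordinate ring is free over the polynomial ring in $x^{p^e},y^{p^e}$, and all endomorphisms which are linear over that ring are differential operators. So the surface is weakly $\mathcal D$-simple.

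The converse of Theorem 1.1 fails for the cone over a smooth cubic surface [Ma]. It remains to find a geometric condition which singles out the weakly $\mathcal D$-simple varieties among those of klt type.
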